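\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title{Algebraic cycles on the fibers of a symplectic resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the motive of an arbitrary fiber $F$ of an arbitrary projective symplectic resolution. It is a direct sum of Tate motives once $(\dim F+1)!$ is inverted, so with these coefficients the Chow groups of $F$ are isomorphic to its homology groups. For conical resolutions fewer primes have to be inverted, and none in dimension at most six. We deduce that the intersection motives attached to a symplectic resolution are pure Artin--Tate along a stratification, and that Fano manifolds with nef and big tangent bundle have Tate Chow motives.
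\end{abstract}
\maketitle

\section{Introduction}

This paper concerns algebraic cycles on holomorphic symplectic varieties. A \emph{symplectic resolution} is a projective birational morphism $f:X\to Y$ onto a normal variety, where $X$ is smooth and carries a closed nondegenerate algebraic $2$-form. Examples include the Springer resolution, Nakajima quiver varieties, the Hilbert--Chow morphism of a symplectic surface, and every birational contraction of a projective hyperk\"ahler variety. The fibers of $f$ are usually singular and reducible. In the examples where they are understood, their cycles behave like those of a variety with a cellular decomposition.

For Springer fibers, De Concini, Lusztig and Procesi \cite{DLP} proved that the Chow groups are isomorphic to the homology groups, and Eberhardt \cite{Eb} showed that the motive is pure Tate. Nakajima \cite{Na} proved the analogue of the first result for quiver varieties of finite type; see also \cite{MN}. These proofs use the particular geometry of each family, and in the motivic Springer theory of \cite{ES} the Tate property of the fibers is a hypothesis to be checked case by case. For a general symplectic resolution, Kaledin \cite{Ka2} proved that the rational cohomology of a fiber is spanned by algebraic classes. This gives no information on homologically trivial cycles. To our knowledge, the injectivity of the cycle map and the Tate property of the motive have not been established in general.

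Our main result gives both. For a subring $\Lambda\subseteq\Q$, let $\DM(\C,\Lambda)$ be Voevodsky's category of motives with coefficients in $\Lambda$, and let $M(V)$ be the motive of a variety $V$. We call a motive \emph{pure Tate} if it is a finite direct sum of objects $\Lambda(i)[2i]$.

\begin{theorem}\label{thm1.1}
Let $f:X\to Y$ be a symplectic resolution and let $F$ be its fiber over a closed point. Put $e=\dim F$ and $\Lambda=\Z[1/(e+1)!]$. Then each $\CH_i(F)_\Lambda$ is a free $\Lambda$-module of finite rank, and the canonical morphism
$$
\bigoplus_{i=0}^{e}\CH_i(F)_\Lambda\otimes\Lambda(i)[2i]\longrightarrow M(F)
$$
is an isomorphism in $\DM(\C,\Lambda)$.
\end{theorem}

A symplectic resolution is semi-small \cite[Lemma 2.11]{Ka1}, so $e\leq\frac12\dim X$.

The geometric input is Kaledin's tilting bundle. D\'evissage turns it into a K\"unneth formula for the higher $G$-theory of $F$; the same d\'evissage computes $G_0$ of a Springer fiber in \cite{BMR}. We then replace $F$ by a finite complex of smooth projective varieties, as Gillet and Soul\'e do in \cite{GS}. The terms of this complex can have arbitrary motives. The K\"unneth formula forces everything except the Tate part to cancel, first for $K$-motives and then for Chow motives. For smooth projective varieties with a full exceptional collection, the passage from $K$-motives to Chow motives was carried out in \cite{MT,BT,Go}.

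\begin{corollary}\label{cor1.2}
With the same notation, the cycle map $\CH_i(F)_\Lambda\to H_{2i}(F,\Lambda)$ is an isomorphism and $H_{2i+1}(F,\Lambda)=0$ for all $i$. In particular, $H_*(F,\Z)$ has no $\ell$-torsion for any prime $\ell>e+1$.
\end{corollary}

The resolution is \emph{conical} if $Y$ is affine, $f$ is equivariant for actions of $\mathbb{G}_m$, and the resulting grading of $\C[Y]$ is nonnegative with $\C[Y]_0=\C$. In this case fewer denominators are needed.

\begin{theorem}\label{thm1.3}
Let $f:X\to Y$ be a conical symplectic resolution, let $F$ be the fiber over the vertex, and put $e=\dim F$. Let $\Lambda=\Z$ if $e\leq3$, and $\Lambda=\Z[1/(e-1)!]$ otherwise. Then $M(X)$, $M(F)$ and $M(X^{\mathbb{G}_m})$ are pure Tate in $\DM(\C,\Lambda)$. In particular, this holds with integral coefficients when $\dim X\leq6$.
\end{theorem}

These results settle the problem with rational coefficients. They do not settle it with integral coefficients: we do not know whether torsion can occur at the small primes inverted above.

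We give two applications. The first concerns the summands of the motivic decomposition theorem of de Cataldo and Migliorini \cite{dCM}.

\begin{theorem}\label{thm1.4}
For every symplectic resolution $f:X\to Y$, there is a stratification of $Y$ such that every direct summand of the relative rational motive $f_*\Q_X$ occurring in the decomposition theorem is pure Artin--Tate on each stratum.
\end{theorem}

The second verifies a consequence of the conjecture of Campana and Peternell \cite{CP} when the tangent bundle is big.

\begin{theorem}\label{thm1.5}
Let $V$ be a Fano manifold of dimension $d$ whose tangent bundle is nef and big. Then its Chow motive with coefficients in $\Z[1/(d-1)!]$ is pure Tate.
\end{theorem}

\emph{Convention}: Varieties are complex unless another field is named, and may be reducible. Fibers carry the reduced structure. Motives are covariant. We write $G_n$ for the $K$-groups of coherent sheaves, so that $G_n=K_n$ on smooth varieties. For the basic properties of $\DM$, including the fully faithful embedding of Chow motives and the formula $\Hom(\Lambda(i)[2i],M(F))=\CH_i(F)_\Lambda$ for proper $F$, we refer to \cite{Vo}.

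\section{The motive of a fiber}

In this section, $f:X\to Y$ is a symplectic resolution, $y\in Y$ is a closed point, $F=f^{-1}(y)$ and $e=\dim F$.

\subsection{A K\"unneth formula}

A vector bundle $\mathcal{E}$ on $X$ is \emph{tilting} if it generates the derived category of $X$ and $\mathrm{Ext}^i(\mathcal{E},\mathcal{E})=0$ for all $i>0$.

\begin{theorem}[{\cite[Theorem 1.4]{Ka2}}]\label{thm2.1}
The point $y$ has an affine \'etale neighborhood $Y'\to Y$ such that $X\times_YY'$ carries a tilting bundle.
\end{theorem}

\begin{proposition}\label{prop2.2}
The group $G_0(F)$ is free of finite rank. For every smooth quasi-projective variety $T$ and every $n\geq0$, the exterior product
$$
G_0(F)\otimes K_n(T)\longrightarrow G_n(F\times T)
$$
is an isomorphism.
\end{proposition}

\begin{proof}
Passing to an \'etale neighborhood of $y$ does not change $F$. So we may assume that $Y=\mathrm{Spec}\,R$ and that $X$ carries a tilting bundle $\mathcal{E}$. Let $\mathfrak{m}\subset R$ be the ideal of $y$, and put $B=\End(\mathcal{E})$, a finite $R$-algebra. By Jouanolou's device and homotopy invariance, we may also assume that $T$ is affine.

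The bundle $\mathcal{E}\boxtimes\mathcal{O}_T$ is tilting on $X\times T$. By \cite[Theorem 7.6]{HV}, the functor $\Phi=R\Hom(\mathcal{E}\boxtimes\mathcal{O}_T,-)$ is an equivalence
$$
D^b(\mathrm{Coh}(X\times T))\cong D^b(\mathrm{mod}(B\otimes\C[T])).
$$
A complex is supported on $F\times T$ if and only if it vanishes after inverting any element of $\mathfrak{m}$. The functor $\Phi$ commutes with these localizations. Hence it identifies the complexes supported on $F\times T$ with the complexes whose cohomology is killed by a power of $\mathfrak{m}$.

By the Artin--Rees lemma, each of these two subcategories is the bounded derived category of its standard heart. The equivalence comes from a functor on complexes, so the two hearts have the same $K$-groups \cite[1.9.8, 1.11.7]{TT}. By Quillen's d\'evissage, the $K$-groups of the first heart are the groups $G_n(F\times T)$.

For the second heart, let $J\subset B$ be the inverse image of the radical of the finite-dimensional algebra $B/\mathfrak{m}B$. Then $B/J$ is a product of matrix algebras over $\C$. Let $S_1,\ldots,S_r$ be its simple modules. A module killed by a power of $\mathfrak{m}$ is killed by a power of $J$. Thus d\'evissage and Morita equivalence show that the functors $P\mapsto S_j\otimes P$ identify $K_n(T)^{\oplus r}$ with the $n$-th $K$-group of the second heart.

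Let $\mathcal{S}_j$ be the complex on $X$ corresponding to $S_j$. It is supported on $F$, and $\Phi(\mathcal{S}_j\boxtimes P)=S_j\otimes P$. We conclude that
$$
K_n(T)^{\oplus r}\longrightarrow G_n(F\times T),\qquad(\alpha_j)\mapsto\sum_j[\mathcal{S}_j]\times\alpha_j,
$$
is an isomorphism. Taking $T$ to be a point and $n=0$ shows that the classes $[\mathcal{S}_j]$ form a basis of $G_0(F)$.
\end{proof}

\subsection{Splitting the weight complex}

Choose a cubical hyperresolution $(F_I)$ of $F$ \cite[Expos\'e I]{GNPP}. It is a diagram of smooth projective varieties over $F$, all of dimension at most $e$, indexed by the nonempty subsets $I$ of a finite set. Put
$$
F_m=\coprod_{|I|=m+1}F_I.
$$
The alternating sums of the face maps make $F_\bullet$ a bounded complex in any covariant additive category of motives.

The diagram is built from finitely many abstract blow-up squares. Therefore it computes the value on $F$ of every homology theory which sends such squares to homotopy pushouts. We use this for singular homology, for the motive $M(-)$, and for $G(-\times T)$, where the property follows from Quillen's localization theorem. In the last case we get, for smooth projective $T$, a spectral sequence
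\begin{equation}\label{eq1}
E^1_{m,n}=K_n(F_m\times T)\Longrightarrow G_{m+n}(F\times T).
\end{equation}

We shall cancel the terms of a complex one at a time, starting from the lowest. This is a standard argument with weight complexes; compare \cite{GS,BS}.

\begin{lemma}\label{lem2.3}
Let $D_\bullet$ be a bounded chain complex in an idempotent complete additive category. Suppose that, for every bounded complex $D'_\bullet$ homotopy equivalent to $D_\bullet$ and every $m$ such that $D'_j=0$ for $j<m$, the differential $D'_{m+1}\to D'_m$ has a section. Then $D_\bullet$ is contractible.
\end{lemma}

\begin{proof}
A section gives a decomposition $D'_{m+1}=D'_m\oplus N$, where $N$ is the kernel of the differential. Removing the contractible summand $D'_m\xrightarrow{\mathrm{id}}D'_m$ leaves a shorter homotopy equivalent complex. Starting from $D_\bullet$, we reach the zero complex in finitely many steps.
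\end{proof}

The category of \emph{$K$-motives} is the idempotent completion of the category of smooth projective varieties with $\Hom(V,W)=K_0(V\times W)$. A morphism of varieties is sent to the structure sheaf of its graph. We denote the $K$-motive of a point by $\mathbf{1}$. For every smooth projective $T$ and every field $L\supseteq\C$, the assignments $V\mapsto K_n(V\times T)$ and $V\mapsto K_0(V_L)$ extend to additive functors on $K$-motives, and graphs act by push-forward.

By \eqref{eq1}, the map $K_0(F_0)\to G_0(F)$ is surjective. Lift a basis of $G_0(F)$ to classes $\xi_1,\ldots,\xi_r\in K_0(F_0)$. They define a morphism of complexes of $K$-motives $\xi:\mathbf{1}^{\oplus r}\to F_\bullet$, with source in degree $0$.

\begin{proposition}\label{prop2.4}
The morphism $\xi$ is a homotopy equivalence.
\end{proposition}

\begin{proof}
Let $D_\bullet$ be its cone. Thus $D_0=F_0$, $D_1=F_1\oplus\mathbf{1}^{\oplus r}$, and $D_m=F_m$ for $m\geq2$.

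Fix a smooth projective $T$. The spectral sequence \eqref{eq1} comes from a finite filtration of the spectrum $G(F\times T)$ whose step of degree $0$ is $K(F_0\times T)$. Exterior product with the $\xi_j$ maps $K(T)^{\oplus r}$ to this step. Filter the cone of $K(T)^{\oplus r}\to G(F\times T)$ by attaching the source in filtration degree $1$. This cone is zero by Proposition \ref{prop2.2}, so we obtain a first quadrant spectral sequence
$$
E^1_{m,n}=K_n(D_m\times T)\Longrightarrow0.
$$

Let $D'_\bullet$ be homotopy equivalent to $D_\bullet$, with $D'_j=0$ for $j<m$. The page $E^2$ can be computed from $D'_\bullet$. Hence $E^2_{j,n}=0$ for all $j<m$ and all $n$. For $s\geq2$, the differential $d^s$ leaving the position $(m,0)$ lands in one of these zero columns, and the one arriving there starts in a negative row. So $E^2_{m,0}=E^\infty_{m,0}=0$. This says that
$$
\Hom(T,D'_{m+1})\longrightarrow\Hom(T,D'_m)
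$$
is surjective. It holds for all smooth projective $T$, and therefore for all their direct summands. Taking $T=D'_m$, we get a section of $D'_{m+1}\to D'_m$. Lemma \ref{lem2.3} now applies.
\end{proof}

To pass to Chow groups we use the integral Riemann--Roch theorem of Pappas. The following form is obtained from \cite[Theorem 2.2]{Pa} by inverting the denominators of the Todd polynomials of degree at most $e$, whose prime factors are at most $e+1$.

\begin{theorem}[\cite{Pa}]\label{thm2.5}
Let $L$ be a field of characteristic $0$ and let $\Lambda=\Z[1/(e+1)!]$. On smooth projective $L$-varieties $V$ of dimension at most $e$, the homomorphisms
$$
\tau_V:K_0(V)_\Lambda\longrightarrow\CH_*(V)_\Lambda,\qquad\alpha\mapsto\mathrm{ch}(\alpha)\,\mathrm{td}(T_V),
$$
commute with push-forward.
\end{theorem}

Each $\tau_V$ is an isomorphism. Indeed, for an integral subvariety $W\subseteq V$ of codimension $q\geq1$, one has $c_j(\mathcal{O}_W)=0$ for $0<j<q$ and
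\begin{equation}\label{eq2}
c_q(\mathcal{O}_W)=(-1)^{q-1}(q-1)!\,[W]
\end{equation}
by \cite[Example 15.3.1]{Fu}. So $\tau_V$ respects the filtrations by codimension, and on graded pieces it is a left inverse of the surjection $[W]\mapsto[\mathcal{O}_W]$. The maps $\tau_V$ also commute with extension of the ground field.

We need one more known fact, a form of the Bloch--Srinivas argument; compare \cite{To,BS}.

\begin{lemma}\label{lem2.6}
Let $u:M\to N$ be a morphism of Chow motives with coefficients in a subring of $\Q$. If $\CH_*(M_L)\to\CH_*(N_L)$ is surjective for every finitely generated field extension $L/\C$, then $u$ has a section.
\end{lemma}

\begin{proof}
For an integral variety $T$, localization gives an exact sequence
$$
\bigoplus_{T'\subsetneq T}\CH_*(T'\times N)\longrightarrow\CH_*(T\times N)\longrightarrow\CH_*(N_{\C(T)})\longrightarrow0,
$$
where $T'$ runs over the integral closed subvarieties. The sequence is functorial in $N$. By induction on $\dim T$, the map $\CH_*(T\times M)\to\CH_*(T\times N)$ is surjective. Hence $\Hom(P,M)\to\Hom(P,N)$ is surjective for every Chow motive $P$. Take $P=N$.
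\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1} and Corollary \ref{cor1.2}]
For a field $L\supseteq\C$, consider the complex $\CH_*((F_\bullet)_L)_\Lambda$. By Theorem \ref{thm2.5}, it is isomorphic to $K_0((F_\bullet)_L)_\Lambda$, compatibly with extension of $L$. Proposition \ref{prop2.4} therefore gives two facts:

(i) this complex has no homology in positive degrees;

(ii) its homology in degree $0$ is free of rank $r$, and is mapped isomorphically under the extension from $\C$ to $L$.

Put
$$
A_i=\mathrm{Coker}\bigl(\CH_i(F_1)_\Lambda\to\CH_i(F_0)_\Lambda\bigr).
$$
By (ii), $A_i$ is a direct summand of a free module of finite rank over the principal ideal domain $\Lambda$, so it is free. Choose liftings $A_i\to\CH_i(F_0)_\Lambda$. They define a morphism of complexes of Chow motives
$$
\varphi:P:=\bigoplus_{i=0}^{e}A_i\otimes\Lambda(i)[2i]\longrightarrow M(F_\bullet),
$$
with source in degree $0$. Let $C_\bullet$ be its cone. By (i) and (ii), the complex $\CH_*((C_\bullet)_L)$ is exact for every $L$. The same is then true for every complex homotopy equivalent to $C_\bullet$. By Lemma \ref{lem2.6}, the lowest differential of such a complex has a section. So $C_\bullet$ is contractible by Lemma \ref{lem2.3}.

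The motive $M(F)$ is the total object of the diagram $M(F_I)$. Hence the cone of the composite $P\to M(F_0)\to M(F)$ has a finite filtration with graded pieces $C_m[m]$, whose connecting morphisms are the differentials of $C_\bullet$. Apply $\Hom(N,-)$ for any object $N$ of $\DM(\C,\Lambda)$. The resulting spectral sequence vanishes on the second page, since $C_\bullet$ is contractible. Thus the cone is zero and $P\cong M(F)$.

Now $\Hom(\Lambda(i)[2i],\Lambda(j)[2j])$ is $\Lambda$ for $i=j$ and is zero otherwise. So push-forward identifies $A_i$ with $\CH_i(F)_\Lambda$, and the isomorphism $P\cong M(F)$ is the canonical morphism of Theorem \ref{thm1.1}.

Finally, singular homology is an additive functor on Chow motives. Since $\varphi$ is a homotopy equivalence, the spectral sequence $H_n(F_m,\Lambda)\Rightarrow H_{m+n}(F,\Lambda)$ has $E^2_{0,2i}=A_i$, through the cycle map, and all its other terms on the second page vanish. This proves Corollary \ref{cor1.2}.
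\end{proof}

\begin{remark}
The theorem fails for general crepant resolutions. Let $V$ be a smooth cubic threefold. The total space of $\mathcal{O}_V(-1)^{\oplus2}$ has trivial canonical bundle, and its zero section can be contracted to a point. The fiber over that point is $V$, and $H^3(V,\Q)\neq0$.
\end{remark}

\subsection{Conical resolutions}

In the conical case the weight complex can be replaced by the fixed locus, and the Todd class is no longer needed. For threefolds we use the following result of Gorchinskiy.

\begin{theorem}[\cite{Go}]\label{thm2.8}
Let $Z$ be a smooth complex projective variety of dimension at most $3$ whose $K$-motive is a direct sum of copies of $\mathbf{1}$. Then its integral Chow motive is pure Tate.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm1.3}]
The components $Z_\alpha$ of $X^{\mathbb{G}_m}$ are smooth closed subvarieties of $F$. So they are projective of dimension at most $e$. Every point of $X$ has a limit as $t\to0$, and the points with a limit as $t\to\infty$ are exactly those of $F$. Let $W$ be either $X$ or $F$. For a suitable order of the components, the Bia\l ynicki-Birula decomposition gives a filtration of $W$ by closed subsets $W_\alpha$ such that $U_\alpha=W_\alpha\setminus W_{\alpha-1}$ is an affine space bundle over $Z_\alpha$. Let $c_\alpha$ be its rank.

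There are no nonzero morphisms $N\to N'[1]$ when $N$ and $N'$ are Chow motives. By induction on $\alpha$, the localization triangles for motives with compact support therefore split, and
$$
M^c(W)\cong\bigoplus_\alpha M(Z_\alpha)(c_\alpha)[2c_\alpha].
$$
Here $M^c(F)=M(F)$, while $M^c(X)$ is a twist of the dual of $M(X)$. So it suffices to show that each $M(Z_\alpha)$ is pure Tate.

Take $W=F$, and let $\Gamma_\alpha\subseteq Z_\alpha\times W_\alpha$ be the closure of the graph of $U_\alpha\to Z_\alpha$. For smooth quasi-projective $T$, pull-back to $\Gamma_\alpha\times T$ followed by push-forward defines a map
$$
K_n(Z_\alpha\times T)\longrightarrow G_n(W_\alpha\times T).
$$
Its composite with restriction to $U_\alpha\times T$ is an isomorphism by homotopy invariance. So the localization sequences split, and
$$
G_0(F\times T)\cong\bigoplus_\alpha K_0(Z_\alpha\times T),
$$
compatibly with exterior products by $K_0(T)$. Fix $Z=Z_\alpha$. By Proposition \ref{prop2.2}, the group $K_0(Z)$ is free of finite rank and
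\begin{equation}\label{eq3}
K_0(Z)\otimes K_0(T)\cong K_0(Z\times T).
\end{equation}
By Yoneda's lemma, the $K$-motive of $Z$ is a sum of copies of $\mathbf{1}$. If $e\leq3$, Theorem \ref{thm2.8} finishes the proof.

Suppose that $e>3$, and let $L=\C(T)$ be a finitely generated extension of $\C$. The restriction $K_0(Z\times T)\to K_0(Z_L)$ is surjective, so \eqref{eq3} shows that $K_0(Z)\to K_0(Z_L)$ is surjective. In \eqref{eq2} we have $q\leq e$, so $(q-1)!$ is a unit of $\Lambda$. It follows that $\CH^*(Z_L)_\Lambda$ is spanned by the monomials in the Chern classes of a fixed basis of $K_0(Z)$. There are finitely many such monomials of degree at most $\dim Z$, and they do not depend on $L$. They define a morphism from a pure Tate motive to $M(Z)$ which satisfies the hypothesis of Lemma \ref{lem2.6}. Hence $M(Z)$ is a direct summand of a pure Tate motive. Pure Tate motives form a category equivalent to that of graded free $\Lambda$-modules of finite rank, so $M(Z)$ is pure Tate.
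\end{proof}

\section{Two applications}

\subsection{Intersection motives}

We use rational coefficients and the categories $\DM(S,\Q)$ of Beilinson motives over a base \cite{CD}. A motive on $S$ is \emph{pure Artin--Tate} if it is a finite sum $\bigoplus_iN_i(-i)[-2i]$, where each $N_i$ is a direct summand of $p_*\Q$ for some finite \'etale morphism $p:S'\to S$.

Let $f:X\to Y$ be a symplectic resolution with $\dim X=2d$. We recall how the decomposition theorem lifts to motives \cite{CH,dCM}. Since $f$ is semi-small, $X\times_YX$ has dimension $2d$. Its top Chow group and its top Borel--Moore homology group both have the components of this dimension as a basis. Using \cite{Ji} for the first identification, we get
$$
\End(f_*\Q_X)=\CH_{2d}(X\times_YX)_\Q\cong H^{BM}_{4d}(X\times_YX,\Q)=\End(Rf_*\Q_X).
$$
So the decomposition of the perverse sheaf $Rf_*\Q_X[2d]$ by strict supports lifts uniquely to a decomposition
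$$
f_*\Q_X=\bigoplus_\alpha\mathcal{I}_\alpha
$$
in $\DM(Y,\Q)$. The $\mathcal{I}_\alpha$ are the summands meant in Theorem \ref{thm1.4}. This construction says nothing about their restrictions to smaller strata, which involve cycles of all dimensions on the fibers.

\begin{proof}[Proof of Theorem \ref{thm1.4}]
Let $\eta$ be any point of the scheme $Y$, and let $K$ be an algebraic closure of its residue field. The geometric fiber $X\times_Y\mathrm{Spec}\,K$ is the fiber of the symplectic resolution $X_K\to Y_K$ over a closed point. As an abstract field, $K$ is isomorphic to $\C$. So Theorem \ref{thm1.1} shows that the rational motive of this fiber is pure Tate. By proper base change, its dual is the pull-back of $f_*\Q_X$ to $\mathrm{Spec}\,K$.

By continuity, $(f_*\Q_X)_\eta$ already becomes pure Tate over a finite extension $p:\eta'\to\eta$. With rational coefficients, every motive $N$ on $\eta$ is a direct summand of $p_*p^*N$. Hence each $(\mathcal{I}_\alpha)_\eta$ is a direct summand of a finite sum of motives $p_*\Q(-i)[-2i]$. For $i\neq j$ we have
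$$
\Hom\bigl(p_*\Q(-i)[-2i],\,p_*\Q(-j)[-2j]\bigr)=\CH^{i-j}(\eta'\times_\eta\eta')_\Q=0.
$$
So the projector defining $(\mathcal{I}_\alpha)_\eta$ preserves the grading by $i$, and $(\mathcal{I}_\alpha)_\eta$ is pure Artin--Tate.

By continuity again, the covering, the projectors and the isomorphisms extend over a dense open subset of the closure of $\eta$. Noetherian induction gives the required stratification.
\end{proof}

Let $\mathcal{I}_Y$ be the summand with full support, whose realization is $IC_Y[-2d]$. The groups $\Hom(\Q_Y,\mathcal{I}_Y(p)[2p])$ play the role of intersection Chow groups of $Y$.

\begin{corollary}
If $f$ is conical, the cycle map
$$
\Hom(\Q_Y,\mathcal{I}_Y(p)[2p])\longrightarrow IH^{2p}(Y,\Q)
$$
is an isomorphism for every $p$.
\end{corollary}

\begin{proof}
It is a direct summand of the cycle map $\CH^p(X)_\Q\to H^{2p}(X,\Q)$, which is an isomorphism by Theorem \ref{thm1.3}.
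\end{proof}

\subsection{Manifolds with nef and big tangent bundle}

Campana and Peternell \cite{CP} conjectured that a Fano manifold $V$ with nef tangent bundle is rational homogeneous. Its motive would then be pure Tate, by the Bruhat decomposition. Let $\mathbb{P}$ be the variety of lines in the fibers of $T^*V$. The tangent bundle is called nef, or big, if $\mathcal{O}_{\mathbb{P}}(1)$ is so.

\begin{proof}[Proof of Theorem \ref{thm1.5}]
The anticanonical bundle of $\mathbb{P}$ is $\mathcal{O}_{\mathbb{P}}(d)$. By the base point free theorem, $\mathcal{O}_{\mathbb{P}}(1)$ is semiample. So the normal graded ring
$$
R=H^0(T^*V,\mathcal{O})=\bigoplus_{k\geq0}H^0(\mathbb{P},\mathcal{O}_{\mathbb{P}}(k))
$$
is finitely generated, and the total space of $\mathcal{O}_{\mathbb{P}}(-1)$ is proper over $\mathrm{Spec}\,R$. This total space surjects onto $T^*V$. Hence $f:T^*V\to\mathrm{Spec}\,R$ is proper. It is projective because $T^*V$ is quasi-projective, and birational because $\mathcal{O}_{\mathbb{P}}(1)$ is big.

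Thus $f$ is a symplectic resolution, conical for the scaling of the fibers of $T^*V$. By semiampleness, the homogeneous functions of positive degree vanish simultaneously only on the zero section. So the fiber over the vertex is $V$, and Theorem \ref{thm1.3} applies with $e=d$.
\end{proof}

\begin{remark}
It follows that on every power of such a manifold, rational and numerical equivalence agree with rational coefficients. In particular, $V$ satisfies Kimura's finite-dimensionality conjecture and Voevodsky's smash-nilpotence conjecture.
\end{remark}

\end{document}
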